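# Commuting interval maps without a common periodic point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct two commuting continuous maps of $[0,1]$ onto itself that have no common periodic point. This answers the question left open by the 1969 counterexamples of Boyce and Huneke to the common fixed point conjecture. Both maps can be taken topologically exact, so that each has a dense set of periodic points. As a consequence, $\mathbb Z^2$ acts on an arc-like continuum with no finite orbit.

## 1. Introduction

Let $I=[0,1]$. Maps of topological spaces are continuous, and $fg$ means $f\circ g$.

### Previous results

In the 1950s Dyer, Shields, Dubins and Isbell [Is] asked whether two commuting self-maps of $I$ must have a common fixed point. Boyce [Boy] and Huneke [Hu] showed that they need not. The following question remained open.

> Must two commuting self-maps of $I$ have a common periodic point?

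Equivalently, must every action of $\mathbb N^2$ on $I$ have a finite orbit? The problem is stated in [AK1, AK2] and is mentioned as a subject of current research in [AM].

Schwartz [Sc] proved that the answer is yes if one of the maps is continuously differentiable. Further partial results are in [AK1, AK2, St, KW, CL]. Alikhani-Koopaei conjectured that commuting maps typically have disjoint sets of periodic points (see [AK2, St]), but to our knowledge no such pair was known.

For group actions, Boroński [Bor] derived from the Boyce–Huneke examples a $\mathbb Z^2$-action on an arc-like continuum with no global fixed point. On a uniquely arcwise connected continuum, by contrast, every action of a countable amenable group has an orbit of at most two points (Shi and Ye [SY]).

### New results

A map $\varphi:I\to I$ is *topologically exact* if every nondegenerate interval is mapped onto $I$ by some iterate of $\varphi$. Such a map has dense periodic points.

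**Theorem 1.** *There are commuting continuous surjections $f,g:I\to I$ such that:*

1. $\operatorname{Per}(f)\cap\operatorname{Per}(g)=\emptyset$;
2. *more generally, $\operatorname{Per}(f^ig^j)\cap\operatorname{Per}(f^kg^l)=\emptyset$ for all integers $i,j,k,l\ge0$ with $il\ne jk$;*
3. *$f^ig^j$ is topologically exact whenever $i,j\ge1$.*

In particular, $fg,f^2g,f^3g,\dots$ are pairwise commuting exact maps whose sets of periodic points are dense and pairwise disjoint.

**Corollary 2.**

1. *Every compact Hausdorff space containing an arc admits an action of $\mathbb N^2$ all of whose minimal sets are Cantor sets.*
2. *There is an action of $\mathbb Z^2$ by homeomorphisms on an arc-like continuum with no finite orbit.*

Although such pairs exist, they are not typical in the Baire sense among commuting pairs.

**Proposition 3.** *In the space of commuting pairs of self-maps of $I$, with the uniform metric, the pairs with a common fixed point form a set with nonempty interior.*

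### Method

One ingredient is the elementary principle on which Dirbák, Hric, Maličký, Snoha and Špitalský base their study of minimal abelian semigroup actions [DHMSS, Lemmas 1 and 2]. The sets of fixed and of periodic points of one acting map are invariant under the whole semigroup, so periodicity at one point constrains its entire orbit. They use this to prove rigidity. We use it in a few steps of Sections 4 and 5. Our construction confines finite orbits to a set on which we can prescribe the dynamics.

Put $A=[0,\frac12]$ and $B=[\frac12,1]$. We arrange that
$$f(A)\subseteq A,\qquad g(B)\subseteq B.$$
The $g$-orbit of a common periodic point $x<\frac12$ can then never enter $B$. On the set of points with this property, we make $f$ advance a colouring by $\mathbb Z/n$, for every $n\ge 2$. Thus $f$ has no periodic point there. The other half of $I$ is treated symmetrically.

The maps are built by successive refinement, as in Boyce's construction. Obtaining each map, on part of the interval, by lifting through the other was suggested by Huneke's example. The refinement step uses the mountain climbing theorem [Ho].

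The main difficulty is that we cannot simply map the points of a finite partition to partition points, since this would create a finite invariant set. Some partition points must be sent into the interior of cells, and mountain climbing from an arbitrary interior position can fail. Section 2 introduces starting positions, called footholds, from which it succeeds and can be repeated at the next level.

## 2. Mountain climbing from a foothold

A *chain* is a nonempty finite linearly ordered set, and a *block* is a set of consecutive elements of a chain. Two elements are *neighbours* if they are distinct and consecutive. We write $x\sim y$ if $x$ and $y$ are equal or neighbours.

A *walk* is a map $u:C\to H$ between chains that preserves $\sim$. It can be read as a sequence in $H$ from either end of $C$. Conversely, we regard a finite sequence with $x_i\sim x_{i+1}$ as a walk.

* The walk $u$ is *rich* if there are $c_1<c_2<c_3$ with $u(c_1)=u(c_3)=\min H$ and $u(c_2)=\max H$. A rich walk is onto.
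* The walk $u$ *rises from* an end $c$ of $C$ if, read from $c$, it reaches $\max H$ before taking any value smaller than $u(c)$. This includes the case $u(c)=\max H$. A sequence *rises* if it rises from its first term.
* An element $c\in C$ is a *foothold* of $u$ if the restriction of $u$ to $C_{\ge c}=\{x\in C:x\ge c\}$ is onto $H$ and rises from $c$.

**Lemma 4.** *Suppose that the restriction of a walk $u:C\to H$ to a block $E$ is rich. Then for every $h\in H$ there is a foothold $c\in E$ of $u$ with $u(c)=h$.*

*Proof.* Take $c_1<c_2<c_3$ in $E$ as in the definition, and let $c$ be the last element of $[c_1,c_2]$ with $u(c)=h$. Then $u\ge h$ on $[c,c_2]$, and $u$ maps $[c_2,c_3]$ onto $H$. ∎

For walks $u:C\to H$ and $v:D\to H$, let $Z(u,v)$ be the following graph. Its vertices are the pairs $(a,b)\in C\times D$ with $u(a)=v(b)$, and this common value is the *height* of the vertex. Vertices $(a,b)$ and $(a',b')$ are *joined* if $a\sim a'$, $b\sim b'$, and
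$$a\ne a'\text{ and }b\ne b'\quad\Longrightarrow\quad u(a)\ne u(a').\tag{2.1}$$
A *path* is a finite sequence of vertices in which consecutive terms are joined. Repetitions are allowed. Both coordinates of a path are walks.

The next lemma is the discrete mountain climbing theorem, with its standard parity proof (cf. [GPY]).

**Lemma 5.** *Let $(a_0,\dots,a_k)$ and $(b_0,\dots,b_l)$ be walks in $C$ and $D$. Suppose that*
$$u(a_0)=v(b_0)=h,\qquad u(a_k)=v(b_l)=h',$$
*and that all $u(a_i)$ and $v(b_j)$ lie in $[h,h']$. Then there is a path in $Z(u,v)$ from $(a_0,b_0)$ to $(a_k,b_l)$ whose first coordinates form exactly the set $\{a_i\}$ and whose second coordinates form exactly the set $\{b_j\}$.*

*Proof.* Consider the graph associated with the two walks $i\mapsto u(a_i)$ and $j\mapsto v(b_j)$. It suffices to connect $(0,0)$ to $(k,l)$ in this graph. Such a path uses every $i$ and every $j$, and $(i,j)\mapsto(a_i,b_j)$ sends it to a path in $Z(u,v)$.

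We may collapse each maximal constant run of either walk to a single term. Indeed, the product of two runs of equal height is connected, by moving one coordinate at a time, and a step in the collapsed graph lifts to a step between corners of two such products.

Regard heights as integers, so that consecutive heights now differ by exactly one. Add to each walk a new first term of height $h-1$ and a new last term of height $h'+1$. Ignoring loops, the degree of a vertex $(i,j)$ is $pp'+qq'$. Here $p$ and $q$ count the higher and the lower neighbours of $i$, and $p'$ and $q'$ count those of $j$.

At an old vertex $p+q=p'+q'=2$, so the degree is even. There are exactly two new vertices, each of degree one, so they lie in the same component. Take a simple path between them and delete its two ends. ∎

**Lemma 6.** *Let $u:C\to H$ and $v:D\to H$ be onto walks.*

*(a) All vertices of $Z(u,v)$ of height $\min H$ or $\max H$ lie in one component, called the* main component. *It projects onto $C$ and onto $D$.*

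*(b) Let $(a,b)$ be a vertex. Suppose that $a$ is either a foothold of $u$ or an end of $C$ from which $u$ rises, and that the same holds for $b$ and $v$. Then $(a,b)$ is in the main component. Moreover, there is a path starting at $(a,b)$ in which each coordinate that starts at a foothold rises.*

*Proof.* (a) Vertices of both extreme heights exist. Given any vertex of height $\min H$ and any vertex of height $\max H$, connect their coordinates by walks that visit all of $C$ and all of $D$, and apply Lemma 5.

(b) Put $C'=C_{\ge a}$ if $a$ is a foothold, and $C'=C$ otherwise. Define $D'$ in the same way. The restrictions $u'=u|_{C'}$ and $v'=v|_{D'}$ are onto, and they rise from $a$ and $b$ respectively. By Lemma 5, $(a,b)$ is connected in $Z(u',v')$ to a vertex of height $\max H$. It therefore lies in the main components of both $Z(u',v')$ and $Z(u,v)$.

By (a), some path in $Z(u',v')$ starts at $(a,b)$ and projects onto $C'$ and $D'$. If $a$ is a foothold, the first coordinate of this path stays in $C_{\ge a}$ and reaches $\max C$, so it rises. The same applies to $b$. ∎

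## 3. A tower of partitions

We construct partitions $P_0,P_1,\dots$ of $I$ into finitely many closed intervals, beginning with $P_0=\{I\}$ and $P_1=\{A,B\}$. The members of $P_n$ are the *cells of level $n$*, and they form a chain ordered from left to right. Each cell $e$ is divided into at least two equal cells of the next level. These are its *children*, and they form a block $e^*$.

We also construct maps $F,G:P_{n+1}\to P_n$ for all $n\ge0$, subject first to the following condition.

**(C1)** $F$ and $G$ are walks, and $FG=GF$ on cells of level at least $2$. For every cell $e$ of level at least $1$, they restrict to maps
$$F_e:e^*\to(Fe)^*,\qquad G_e:e^*\to(Ge)^*.$$

A cell $e$ of level $n\ge1$ is an *$A$-cell* if $G^{n-1}e=A$. It is a *$B$-cell* if $F^{n-1}e=B$. It is *ordinary* if it is neither.

We impose each of the following conditions **together with its mirror image**. The mirror image is obtained by exchanging $F$ with $G$ and $A$ with $B$. The order on the chains is not reversed.

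**(C2)** Let $e$ have level $n\ge1$. If $e$ is not an $A$-cell, then $F_e$ is rich. If $e$ is an $A$-cell, then:

* $F_e$ is constant, and its value $\sigma(e)$ is an $A$-cell of level $n$;
* $e^*$ is split into $n+1$ blocks, labelled by $\mathbb Z/(n+1)$, and $G_e$ is rich on each block.

In the latter case, the *colour* $\chi(c)$ of a child $c\in e^*$ is the label of its block.

**(C3)** If $e,e'$ are neighbours of level at least $2$ with $Fe\ne Fe'$ and $Ge\ne Ge'$, then $FGe\ne FGe'$.

**(C4)** If $e$ is an $A$-cell of level at least $2$ and $e'$ is a neighbour of $e$, then $Fe=Fe'$ and $e'$ is not an $A$-cell.

**(C5)** Let $e,e'$ be neighbours with $Fe=Fe'$, and let $c\in e^*$ and $c'\in(e')^*$ be the children at their common endpoint. Then $Fc=Fc'$. Moreover, if $e$ is not an $A$-cell, then $F_e$ rises from $c$.

**(C6)** If $e$ is an $A$-cell of level $n\ge2$, then $\chi(\sigma(e))=\chi(e)+1$ in $\mathbb Z/n$.

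**Proposition 7.** *There is a tower satisfying (C1)–(C6) and their mirror images.*

The proof occupies the rest of this section.

### The first two levels

On $P_1$, both $F$ and $G$ have the constant value $I$. Divide each of $A$ and $B$ into eight children, forming two blocks of four, and define $F$ and $G$ from left to right as follows.

| | children of $A$ | children of $B$ |
|---|---|---|
| $F$ | $AAAA\ \ AAAA$ | $ABAB\ \ ABAB$ |
| $G$ | $ABAB\ \ ABAB$ | $BBBB\ \ BBBB$ |

Condition (C1) is clear, and (C2) holds at level $1$ with $\sigma(A)=A$ and $\sigma(B)=B$. No two neighbours of level $2$ differ in both $F$ and $G$, which gives (C3). Condition (C4) can be read from the table.

The two level $2$ cells at $\frac12$ both have $(F,G)=(A,B)$. Read from $\frac12$, the onto walk $F_B$ starts at $\min P_1$, and $G_A$ starts at $\max P_1$. Both therefore rise, and (C5) holds at level $1$.

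We record some consequences of this table and (C1), valid at all levels as they are constructed.

* On levels at least $2$, $F$ sends cells inside $A$ to cells inside $A$, and $G$ sends cells inside $B$ to cells inside $B$. Hence $A$-cells lie in $A$ and $B$-cells lie in $B$. No cell is of both kinds.
* A cell $e$ of level at least $2$ is an $A$-cell if and only if $Ge$ is one. It is a $B$-cell if and only if $Fe$ is one.
* The parent $\hat e$ of an $A$-cell $e$ of level $n\ge2$ is an $A$-cell. Indeed, $G^{n-2}e$ is an $A$-cell of level $2$, so its parent $G^{n-2}\hat e$ is $A$. The mirror statement also holds. In particular, the colours in (C6) are defined.

### The inductive step

Let $n\ge2$. Assume that the tower is defined through level $n$, that (C1), (C3) and (C4) hold there, and that (C2), (C5) and (C6) hold for cells $e$ of level less than $n$.

For $e\in P_n$, the walks $F_{Ge}$ and $G_{Fe}$ both take values in $(FGe)^*$. Put
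$$Z_e=Z(F_{Ge},G_{Fe}).$$
Its vertices are the pairs $(a,b)\in(Ge)^*\times(Fe)^*$ with $Fa=Gb$.

We shall choose a path $(a_1,b_1),\dots,(a_m,b_m)$ in $Z_e$, divide $e$ into $m$ equal children $e_1<\dots<e_m$, and set
$$Ge_i=a_i,\qquad Fe_i=b_i.\tag{3.1}$$

If $e$ is ordinary, then $Ge$ is not an $A$-cell and $Fe$ is not a $B$-cell. Both walks defining $Z_e$ are then rich, so Lemma 6 applies to $Z_e$.

**Step 1: defining $\sigma$.** Let $e\in P_n$ be an $A$-cell with parent $\hat e$. Since $Ge$ is an $A$-cell, $F_{Ge}$ has the constant value $\sigma(Ge)\in(FGe)^*$. Also $Fe=\sigma(\hat e)$ is an $A$-cell of level $n-1$, so $G_{Fe}$ is rich on each of the $n$ blocks of $(Fe)^*$.

By Lemma 4 we can choose a foothold $\sigma(e)\in(Fe)^*$ of $G_{Fe}$ such that
$$G\sigma(e)=\sigma(Ge),\qquad \chi(\sigma(e))=\chi(e)+1.\tag{3.2}$$
The first equation shows that $\sigma(e)$ is an $A$-cell. It also shows that $(a,\sigma(e))$ is a vertex of $Z_e$ for every $a\in(Ge)^*$. For $B$-cells we make the mirror choice.

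**Step 2: matching neighbours.** For each pair of neighbours $e,e'\in P_n$ we choose vertices $(a,b)\in Z_e$ and $(a',b')\in Z_{e'}$, called the *ports* at their common endpoint. They will have the following properties.

**(P1)** If $Ge=Ge'$, then $a=a'$. Otherwise $a$ and $a'$ are the children of $Ge$ and $Ge'$ at the common endpoint of these two cells. The same holds for $F$, $b$ and $b'$.

**(P2)** If $e$ is an $A$-cell, then $b=\sigma(e)$. If $e$ is a $B$-cell, then $a=\sigma(e)$. The same holds for $e'$.

**(P3)** If $e$ is ordinary, then $(a,b)$ lies in the main component of $Z_e$. There is also a path starting at $(a,b)$, called a *launch*, whose first coordinate rises if $Ge=Ge'$ and whose second coordinate rises if $Fe=Fe'$. The same holds for $e'$.

By (C4), a pair containing an $A$-cell contains exactly one, and it satisfies $Fe=Fe'$. It also satisfies $Ge\ne Ge'$, because exactly one of $Ge,Ge'$ is an $A$-cell. Thus $A$-cells occur only in Case 2 below. Likewise, $B$-cells occur only in Case 3.

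*Case 1: $Fe\ne Fe'$ and $Ge\ne Ge'$.* Here (P1) dictates $a,a',b,b'$. By (C3), $FGe$ and $FGe'$ are neighbours. The cells $Fa$ and $Fa'$ are children of these two cells respectively, and $Fa\sim Fa'$. So they are the children at the common endpoint of $FGe$ and $FGe'$. The same is true of $Gb$ and $Gb'$.

Hence $Fa=Gb$ and $Fa'=Gb'$, and both ports are vertices of extreme height. They lie in the main components by Lemma 6(a). One-term paths serve as launches.

*Case 2: $Fe=Fe'$ and $Ge\ne Ge'$.* Here (P1) dictates $a$ and $a'$. The cells $Ge$ and $Ge'$ are neighbours of level $n-1$, and
$$FGe=GFe=GFe'=FGe'.$$
By (C5), $Fa=Fa'$. Call this cell $h$.

Since $Fe$ is not a $B$-cell, $G_{Fe}$ is rich. Let $b=b'$ be a foothold of $G_{Fe}$ with $Gb=h$. If one of the two cells, say $e$, is an $A$-cell, then $h=\sigma(Ge)$, and we take the particular foothold $b=\sigma(e)$. This gives (P2).

If $e$ is ordinary, then $Ge$ is not an $A$-cell, so $F_{Ge}$ rises from $a$ by (C5). Lemma 6(b) now gives (P3). The same argument applies to $e'$.

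*Case 3: $Fe\ne Fe'$ and $Ge=Ge'$.* This is the mirror image of Case 2.

*Case 4: $Fe=Fe'$ and $Ge=Ge'$.* Both cells are ordinary, and $Z_e=Z_{e'}$. By Lemma 4, choose footholds $a=a'$ of $F_{Ge}$ and $b=b'$ of $G_{Fe}$ with $Fa=Gb$. Lemma 6(b) gives (P3).

**Step 3: choosing the paths.** The path for $e$ starts at the port at its left endpoint and ends at the port at its right endpoint. At the endpoints $0$ and $1$ of $I$ there is no port, and the corresponding requirements are omitted.

* *If $e$ is ordinary,* begin with the left launch. Continue inside the main component until both coordinates have become rich walks, which is possible by Lemma 6(a). Then go to the last vertex of the right launch, and follow that launch backwards.
* *If $e$ is an $A$-cell,* keep the second coordinate equal to $\sigma(e)$. For the first coordinate take a walk in $(Ge)^*$ that has the prescribed first and last terms and whose consecutive terms are distinct. Let it run back and forth often enough to be split into $n+1$ blocks, on each of which it is rich. By Step 1 and (P2), this gives a path in $Z_e$ between the ports.
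* *If $e$ is a $B$-cell,* make the mirror choice.

Each path has at least three terms. Define $P_{n+1}$, $F$ and $G$ by (3.1).

**Step 4: verification.** The construction is mirror symmetric, so it suffices to check the conditions as stated.

*(C1).* The maps $F$ and $G$ preserve $\sim$ within each $e^*$ because we used a path. They preserve it between children of neighbouring cells by (P1). They map $e^*$ into $(Fe)^*$ and $(Ge)^*$ by construction. Finally,
$$FGe_i=Fa_i=Gb_i=GFe_i.$$

*(C2) and (C6) at level $n$.* These follow from Steps 1 and 3.

*(C3) at level $n+1$.* For two children of the same cell, this is (2.1). Suppose that neighbouring children of distinct cells $e,e'$ differ in both $F$ and $G$. By (P1), the pair $e,e'$ is in Case 1. The $FG$-images of the two children then have the distinct parents $FGe$ and $FGe'$, so they are distinct.

*(C4) at level $n+1$.* Let $c$ be an $A$-cell of level $n+1$, and let $c'$ be a neighbour of $c$. The parent $e$ of $c$ is an $A$-cell. We have $Fc=Fc'$ and $Gc\ne Gc'$: this follows from Step 3 if $c'\in e^*$, and from (P1) in Case 2 otherwise. So $Gc'$ is a neighbour of the $A$-cell $Gc$. By (C4) at level $n$, $Gc'$ is not an $A$-cell, and hence neither is $c'$.

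*(C5) at level $n$.* If $Fe=Fe'$, then $Fc=b=b'=Fc'$ by (P1). The pair is in Case 2 or Case 4, so $e$ is not a $B$-cell. If $e$ is not an $A$-cell either, it is ordinary. Read from the common endpoint, its path begins with a launch whose second coordinate rises. Any continuation of a rising walk rises, so $F_e$ rises from $c$.

This completes the induction and proves Proposition 7. ∎

## 4. Proof of Theorem 1

### The maps

Cells of level $n$ have length at most $2^{-n}$. Given $x\in I$, choose nested cells $e_n\in P_n$ containing $x$. By (C1), the cells $Fe_n$ are nested, and so are the cells $Ge_n$. Define
$$\{f(x)\}=\bigcap_{n\ge1}Fe_n,\qquad \{g(x)\}=\bigcap_{n\ge1}Ge_n.$$
Two cells of level $n$ containing $x$ are equal or neighbours, and so are their images. The definition therefore does not depend on the choice of the $e_n$. It follows that
$$f(e)\subseteq Fe,\qquad g(e)\subseteq Ge\tag{4.1}$$
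for every cell $e$ of level at least $1$.

If $|x-y|$ is less than the length of every cell of level $n$, then $x$ and $y$ lie in cells $e\sim e'$ of that level. Hence $|f(x)-f(y)|\le2^{2-n}$. Thus $f$ is continuous, and so is $g$.

By (4.1), both $fg(x)$ and $gf(x)$ lie in $FGe_n=GFe_n$ for all $n\ge2$. Therefore $fg=gf$.

Applying (4.1) to the children of an $A$-cell or a $B$-cell gives
$$f(e)\subseteq\sigma(e)\ \text{ for $A$-cells }e,\qquad g(e)\subseteq\sigma(e)\ \text{ for $B$-cells }e.\tag{4.2}$$
In particular, $f(A)\subseteq A$ and $g(B)\subseteq B$.

We also have
$$f(\tfrac12)\ne\tfrac12.\tag{4.3}$$
Indeed, the two level $2$ cells at $\frac12$ fall under Case 4, so $f(\frac12)$ lies in a foothold $b\in A^*$ of $G_A$. The restriction of $G_A$ to the children $\ge b$ is onto $\{A,B\}$. Hence $b$ is not the last child of $A$, and $\frac12\notin b$.

### Proof of (1)

Suppose that $\operatorname{Per}(f)\cap\operatorname{Per}(g)$ is nonempty. This set is invariant under $f$ and $g$, so by (4.3) it contains a point $x\ne\frac12$. Assume $x<\frac12$; the other case is the mirror image.

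The $g$-orbit of $x$ never enters $B$, since otherwise it would stay in $B$ and could not return to $x$. Choose $p\ge1$ with $f^p(x)=x$, take $n>p$, and let $e$ be a cell of level $n$ containing $x$. By (4.1), the level $1$ cell $G^{n-1}e$ contains the point $g^{n-1}(x)$, which is not in $B$. Thus $e$ is an $A$-cell.

By (4.2), the point $x=f^p(x)$ also lies in the $A$-cell $\sigma^p(e)$. Distinct $A$-cells of level $n$ are disjoint by (C4), so $\sigma^p(e)=e$. But (C6) gives
$$\chi(\sigma^p(e))=\chi(e)+p\quad\text{in }\mathbb Z/n.$$
Hence $n$ divides $p$, contradicting $n>p\ge1$.

### Proof of (2)

Suppose that $\varphi=f^ig^j$ and $\psi=f^kg^l$ have a common periodic point. After replacing them by iterates, which preserves $il\ne jk$, we may assume that
$$Y=\operatorname{Fix}(\varphi)\cap\operatorname{Fix}(\psi)\ne\emptyset.$$
The set $Y$ is invariant under $f$ and $g$, and $f^{i+k}g^{j+l}$ is the identity on $Y$. Both exponents are positive, so $f$ and $g$ restrict to commuting bijections of $Y$. On $Y$ we have
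$$f^{il-jk}=\varphi^l\psi^{-j}=\mathrm{id},\qquad g^{il-jk}=\psi^i\varphi^{-k}=\mathrm{id}.$$
This contradicts (1).

### Surjectivity and proof of (3)

Let $e$ be a cell of level at least $1$ that is not an $A$-cell. No descendant of $e$ is an $A$-cell, so by (C2) the map $F$ sends the descendants of $e$ onto the descendants of $Fe$. By (4.1), the compact set $f(e)$ is dense in $Fe$, and hence $f(e)=Fe$. Similarly, $g(e)=Ge$ if $e$ is not a $B$-cell. In particular $f(B)=I=g(A)$, so both maps are onto.

No cell is both an $A$-cell and a $B$-cell. Every cell of level $n\ge1$ is therefore mapped onto a cell of level $n-1$ by at least one of $f$ and $g$. Since $f$ and $g$ are commuting surjections, it follows that $f^rg^s(e)=I$ for all $e\in P_n$ and all $r,s\ge n$. Every nondegenerate interval contains a cell, so (3) follows. ∎

## 5. The remaining proofs

**Proof of Corollary 2.** The maps $f,g$ have no nonempty finite common invariant set. In such a set, the $f$-periodic points would form a nonempty finite $g$-invariant set, which would contain a $g$-periodic point.

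(1) Let $M\subseteq I$ be a minimal set of the action generated by $f$ and $g$. It is infinite. By [DHMSS, Lemma 5], a compact Hausdorff space with an isolated point and a minimal abelian semigroup action is finite. So $M$ has no isolated points.

If $M$ contained a nondegenerate interval, exactness of $fg$ would give $M=I$. This is impossible, because $\operatorname{Fix}(f)$ is a nonempty closed invariant set, and it is proper by (4.3). Thus $M$ is a Cantor set.

Now identify $I$ with an arc in a compact Hausdorff space $X$. By Tietze's theorem there is a retraction $r:X\to I$. The maps $fr$ and $gr$ commute, and the minimal sets of the action they generate are exactly those of $f,g$ in $I$.

(2) We use the construction in [Bor]. The inverse limit $\varprojlim(I,fg)$ is an arc-like continuum on which $f$ and $g$ act coordinatewise. The two induced maps commute, and their composition is the shift homeomorphism, so both are homeomorphisms. A finite orbit would project to a nonempty finite common invariant set of $f$ and $g$. ∎

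**Proof of Proposition 3.** Let $U$ be the set of maps $\varphi:I\to I$ satisfying
$$\varphi(\tfrac14)<\tfrac14,\qquad \varphi<\tfrac34\ \text{ on }[0,\tfrac12],\qquad \varphi(x)>x\ \text{ on }[\tfrac12,\tfrac34].$$
This set is open and nonempty. The commuting pairs in $U\times U$ thus form a relatively open set, which is nonempty because it contains the pairs $(\varphi,\varphi)$.

Let $\varphi,\psi\in U$ commute. Both have fixed points in $[0,\frac12]$. Let $s$ and $t$ be the largest such fixed points of $\varphi$ and $\psi$ respectively. The point $\psi(s)$ is fixed by $\varphi$ and is less than $\frac34$, so $\psi(s)\le s$. Since $\psi(\frac12)>\frac12$, the map $\psi$ has a fixed point in $[s,\frac12)$, and so $s\le t$. By symmetry $t\le s$. Hence $s=t$ is a common fixed point. ∎

By Schwartz's theorem, neither map in Theorem 1 can be continuously differentiable. We do not know whether both can be Lipschitz.
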